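\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\K}{\mathcal K}
\newcommand{\CO}{\mathcal O}
\newcommand{\CT}{\mathcal T}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\qq}{\mathbb Q}
\newcommand{\rr}{\mathbb R}
\newcommand{\cc}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ad}{\operatorname{Ad}}
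\newcommand{\diag}{\operatorname{diag}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\la}{\mathsf a}
\newcommand{\lb}{\mathsf b}
\newcommand{\wh}{\widehat}

\title[Pure infiniteness is not a homotopy invariant]{Pure infiniteness is not a homotopy invariant of simple nuclear $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{46L05, 46L35, 46L80, 46L85}

\begin{document}
\begin{abstract}
We show that every unital Kirchberg algebra $D$ contains a unital, simple, nuclear $C^*$-subalgebra $A$ which is not purely infinite, although the inclusion $A\subseteq D$ is a homotopy equivalence. Every nonzero projection in the tensor product of $A$ with any $C^*$-algebra is properly infinite. For each $d\ge1$, the algebra $A$ has a hereditary subalgebra $H$ such that $M_d(H)$ is projectionless and $M_{d+1}(H)\cong A\otimes\K$. This strengthens a recent theorem of Ma and Zheng. The UCT is not assumed.
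\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:introduction}

A Kirchberg algebra is a separable, simple, nuclear, purely infinite $C^*$-algebra. By the Kirchberg--Phillips theorem \cite{Phillips,Gabe}, a unital Kirchberg algebra is determined by its $KK$-class and the position of its unit, and hence by its unital homotopy type. Pure infiniteness cannot be weakened here to infiniteness of the unit, as R\o rdam's simple nuclear algebra with a finite and an infinite projection shows \cite{Rordam}. That algebra has since been given an equivariant variant by Suzuki \cite{Suzuki} and a groupoid model by Keuppens and Mart\'inez \cite{KM}. In all these examples a nonzero finite projection distinguishes the algebra from a Kirchberg algebra.

Ma and Zheng recently proved that such a projection need not exist. They constructed a separable, unital, simple, nuclear $C^*$-algebra in the UCT class which has a nonzero projectionless hereditary subalgebra, and whose stabilization has no nonzero finite projection \cite{MZ}. This settled \cite[Question~7.7]{Rordam} and \cite[Problem~LXXIV]{STW}. Their theorem does not prescribe the $K$-theory of the algebra. It also leaves open whether pure infiniteness can be detected by finer data, such as families of projections over a compact space, the topology of the unitary group, or projections in tensor products. All these data depend only on the homotopy type of the algebra, which suggests the following question.

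\begin{question}\label{question}
Let $A$ be a separable, unital, simple, nuclear $C^*$-algebra that is homotopy equivalent to a Kirchberg algebra. Is $A$ purely infinite? Is this true at least when $A$ is homotopy equivalent to $\CO_2$?
\end{question}

Such an algebra is not stably finite, so the answer is positive if it absorbs the Jiang--Su algebra $\mathcal Z$ \cite[Theorem~3]{GJS}. The closest negative result we know concerns stably finite algebras. Toms found a simple nuclear algebra that is not $\mathcal Z$-stable, but agrees with a $\mathcal Z$-stable one on every homotopy invariant functor commuting with countable inductive limits \cite{Toms}. Question~\ref{question} concerns an actual homotopy equivalence, so it involves no continuity assumption on the invariants.

We show that the answer is negative for every unital Kirchberg algebra.

\begin{maintheorem}\label{main}
Let $D$ be a unital Kirchberg algebra. There is a simple nuclear $C^*$-subalgebra $A\subseteq D$, containing $1_D$, with the following properties.
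\begin{enumerate}
\item There is a point-norm continuous path $(\Theta_s)_{s\in[0,1]}$ of unital endomorphisms of $D$ such that
\[
 \Theta_0=\id_D,\qquad \Theta_s(A)\subseteq A\quad(0\le s\le1),\qquad \Theta_1(D)\subseteq A.
\]
Thus the inclusion $A\subseteq D$ is a unital homotopy equivalence.
\item For every $C^*$-algebra $P$, every nonzero projection in $A\otimes P$ is properly infinite.
\item For every $d\ge1$ there is a hereditary subalgebra $H_d\subseteq A$ such that $M_d(H_d)$ is projectionless and $M_{d+1}(H_d)\cong A\otimes\K$.
\end{enumerate}
In particular, $A$ is not purely infinite.
\end{maintheorem}

Taking $D=\CO_2$, $P=\K$ and $d=1$ recovers the theorem of Ma and Zheng. Part~(3) is a projectionless form of R\o rdam's result that stability does not pass from a matrix algebra to its corner \cite{RordamStable}. Part~(1) has the following consequences.

\begin{corollary}\label{cor}
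\leavevmode
\begin{enumerate}
\item Let $G_0,G_1$ be countable abelian groups and let $g\in G_0$. There is a separable, unital, simple, nuclear $C^*$-algebra $A$ in the UCT class which satisfies \textup{(2)} and \textup{(3)} of Theorem~\ref{main} and has $(K_0(A),[1_A],K_1(A))\cong(G_0,g,G_1)$.
\item There is a separable, unital, simple, nuclear $C^*$-algebra $A$ which is homotopy equivalent to $\CO_2$ and is not purely infinite. Any two nonzero projections in $A\otimes\K$ are equivalent.
\item Among separable, unital, simple, nuclear $C^*$-algebras, none of the following is invariant under unital homotopy equivalence: pure infiniteness, $\mathcal Z$-stability, finite nuclear dimension, real rank zero.
\end{enumerate}
\end{corollary}

We obtain $A\subseteq D$ as a corner of an inclusion $R\subseteq\wh R$ of Toeplitz--Pimsner algebras. The coefficients of $\wh R$ are functions of a time $t\in\rr$, a cone parameter, and countably many points of $S^3$. Each copy of $S^3$ is assigned a threshold, and before that time the coefficients of $R$ see this copy only through the Hopf map $S^3\to S^2$. The resulting line bundles prevent $R$ from being purely infinite. Forward translation in time preserves $R$ and eventually passes each threshold, so it moves all of $\wh R$ asymptotically into $R$. After a correction by unitaries, this flow converges and gives the path $(\Theta_s)$.

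Several ingredients come from earlier work. The use of Euler classes goes back to Villadsen \cite{Villadsen}. The maps that freeze finitely many spheres, relabel the others and twist by Hopf bundles are adapted from R\o rdam \cite{Rordam}, as is the argument by distinct representatives. The idea of making projections infinite by means of a semigroup of endomorphisms homotopic to the identity is taken from Ma and Zheng \cite{MZ}, and the real translation parameters follow Kishimoto and Kumjian \cite{KK}. Kumjian \cite{Kumjian} used Toeplitz--Pimsner algebras to produce Kirchberg algebras in a given $KK$-class. What we add is the system of thresholds, the extra module $\wh E_0$ that allows an arbitrary $KK$-class without losing the Euler class obstruction, and the passage from the flow to a homotopy equivalence. The algebras of \cite{Rordam,Suzuki,MZ} are not used in the proof.

\subsection*{Outline of the paper}
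Section~\ref{sec:preliminaries} states the results we quote and proves the topological lemma. The coefficient algebras and their correspondences are built in Section~\ref{sec:construction}. In Section~\ref{sec:homotopy} we define $A$ and prove the first two parts of Theorem~\ref{main}. The third part and Corollary~\ref{cor} are proved in Section~\ref{sec:hereditary}.

\section{Preliminaries}\label{sec:preliminaries}

We write $\N=\{0,1,2,\dots\}$, and $\K$ for the compact operators on $\ell^2(\N)$. Ideals are closed and two-sided unless we say otherwise, tensor products of $C^*$-algebras are minimal, and inner products are linear in the second variable. We call an algebra projectionless if $0$ is its only projection.

Cuntz subequivalence is denoted by $\precsim$. We use the following standard facts about positive elements; see \cite{KR}. If $\|a-b\|<\epsilon$, then $(a-\epsilon)_+\precsim b$. If $b$ is full, then for every $a$ and every $\epsilon>0$ there is $l$ with $(a-\epsilon)_+\precsim b^{\oplus l}$. Consequently a full properly infinite projection dominates every positive element. A simple $C^*$-algebra other than $\cc$ is purely infinite if and only if all its nonzero positive elements are Cuntz equivalent. In that case every nonzero hereditary subalgebra contains an infinite projection, and every element of $K_0$ is the class of a nonzero projection \cite{Cuntz}.

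A correspondence over a $C^*$-algebra $B$ is a right Hilbert $B$-module $E$ with a left action of $B$ by adjointable operators. Its Fock module is $\CF(E)=\bigoplus_{k\ge0}E^{\otimes k}$, where $E^{\otimes0}=B$. The Toeplitz--Pimsner algebra $\CT(E)$ is the $C^*$-algebra of operators on $\CF(E)$ generated by $B$ and the creation operators $T_\xi\colon\zeta\mapsto\xi\otimes\zeta$ for $\xi\in E$. The map $\xi\mapsto T_\xi$ is linear and
\begin{equation}\label{toeplitz}
 T_{b\xi b'}=bT_\xi b',\qquad T_\xi^*T_\eta=\langle\xi,\eta\rangle\qquad(b,b'\in B,\ \xi,\eta\in E).
\end{equation}
One defines $T_\mu$ for $\mu\in E^{\otimes k}$ in the same way. The products $T_\mu T_\nu^*$ span a dense subspace of $\CT(E)$. Compression to $E^{\otimes0}$ is a conditional expectation $\Phi\colon\CT(E)\to B$, and it annihilates $T_\mu T_\nu^*$ unless both $\mu$ and $\nu$ have length zero.

\begin{theorem}[{\cite[Theorems~3.4 and~4.4]{Pimsner}, \cite[Theorem~7.2]{Katsura}}]\label{pimsner}
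Let $B$ be separable, and let $E$ be a separable full correspondence over $B$ with injective left action. Then $\CT(E)$ is universal for the relations \eqref{toeplitz}, and the inclusion $B\subseteq\CT(E)$ is a $KK$-equivalence. If $B$ is nuclear, so is $\CT(E)$.
\end{theorem}

We need the classification results of Kirchberg and Phillips for targets that are not purely infinite. Kirchberg algebras are $\CO_\infty$-stable \cite{KP}, so a unital $*$-homomorphism from a unital Kirchberg algebra is full, nuclear and strongly $\CO_\infty$-stable in the sense of \cite{Gabe}. The next statement is therefore a special case of \cite[Theorems~A, B and~C]{Gabe}.

\begin{theorem}\label{classification}
Let $D$ be a unital Kirchberg algebra, and let $P$ be a separable unital $C^*$-algebra with properly infinite unit.
\begin{enumerate}
\item Every element of $KK(D,P)$ that sends $[1_D]$ to $[1_P]$ is the class of a unital $*$-homomorphism.
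\item If two unital $*$-homomorphisms $\varphi,\psi\colon D\to P$ have the same $KK$-class, there is a continuous path $(v_s)_{s\ge0}$ of unitaries in $P$ with $v_s\varphi(x)v_s^*\to\psi(x)$ for all $x\in D$.
\item If $P$ is a Kirchberg algebra and some invertible element of $KK(D,P)$ sends $[1_D]$ to $[1_P]$, then $D\cong P$.
\end{enumerate}
\end{theorem}

We also use that the natural map from $KK(D,P)$ to the $E$-theory group of $(D,P)$ is an isomorphism when $D$ and $P$ are separable and $D$ is nuclear; see \cite{CH} and \cite[Section~25.6]{Blackadar}. An asymptotic morphism from $D$ to $P$ thus has a class in $KK(D,P)$. This class is homotopy invariant and compatible with composition by $*$-homomorphisms.

We regard $S^3$ as the unit sphere of $\cc^2$, on which $\T$ acts by scalars. The following is the form of the Euler class obstruction of \cite{Villadsen,Rordam} that we need.

\begin{lemma}\label{euler}
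Let $(c_{li})$ be a $p\times p$ matrix over $\N$ with nonzero diagonal entries. Suppose that $f_1,\dots,f_p\colon(S^3)^p\to\cc$ are continuous and
\[
 f_l(g_1y_1,\dots,g_py_p)=g_1^{c_{l1}}\cdots g_p^{c_{lp}}f_l(y_1,\dots,y_p)\qquad(g\in\T^p).
\]
Then $f_1,\dots,f_p$ have a common zero.
\end{lemma}
\begin{proof}
The quotient $(S^3)^p/\T^p=(\cc P^1)^p$ has cohomology ring $\Z[x_1,\dots,x_p]/(x_1^2,\dots,x_p^2)$, where $x_i$ is the hyperplane class of the $i$-th factor. The function $f_l$ is a section of a line bundle with first Chern class $\sum_ic_{li}x_i$. The direct sum of these bundles has Euler class
\[
 \prod_{l=1}^p\sum_{i=1}^pc_{li}x_i=\Bigl(\sum_{\sigma\in\operatorname{Sym}(p)}\prod_{l=1}^pc_{l\sigma(l)}\Bigr)x_1\cdots x_p.
\]
All terms in the coefficient are nonnegative, and the identity permutation contributes a positive one. Hence the direct sum has no nowhere vanishing section.
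\end{proof}

\section{Construction of the correspondences}\label{sec:construction}

Fix a unital Kirchberg algebra $D$. In this section we construct $C^*$-algebras $B\subseteq\wh B$ and correspondences $E\subseteq\wh E$ over them.

The algebra $Q=C_0(\rr^2)\otimes D$ embeds in a cone, so it is quasidiagonal by \cite{Voiculescu}. It therefore embeds in $\prod_{m\ge1}M_{k_m}/\bigoplus_{m\ge1}M_{k_m}$ for suitable integers $k_m\ge1$. Let $F\subseteq\prod_{m\ge1}M_{k_m}$ be its preimage. We have an extension
\[
 0\longrightarrow\bigoplus_{m\ge1}M_{k_m}\longrightarrow F\xrightarrow{\ q\ }Q\longrightarrow0,
\]
so $F$ is separable and nuclear. Write $F^+=F+\cc1\subseteq\prod_mM_{k_m}$, and let $e^{(m)}_{j}$, for $1\le j\le k_m$, be the diagonal matrix units of the $m$-th block. We also set $k_0=1$.

Let $I$ be the set of finite words, including the empty word, in distinct letters $\la_1,\la_2,\dots$ and $\lb_1,\lb_2,\dots$. Choose finite sets $I_1\subseteq I_2\subseteq\cdots$ with union $I$, and put
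\[
 Y=(S^3)^I,\qquad\Omega=\rr\times(0,1]\times Y.
\]
Points of $\Omega$ are written $\omega=(t,r,y)$. Fix a point $y^*\in Y$ and a countable dense set $Y_0\subseteq Y$. Consider the tuples $(m,t,r,S,y)$ in which $m\in\N$, $t\in\qq$, $r\in\qq\cap(0,1]$, $y\in Y_0$, and $S\subseteq I$ is a finite set satisfying
\begin{equation}\label{large}
 \{\lb_ji:1\le j\le k_m,\ i\in I_m\}\subseteq S\qquad\text{if }m\ge1.
\end{equation}
There are countably many of them. List them as $(m_n,t_n,r_n,S_n,y^{(n)})$, $n\ge1$, in such a way that each tuple occurs infinitely often.

Let $\tau\colon I\to\rr$ be additive under concatenation, with $\tau(\la_n)=t_n$ and $\tau(\lb_j)=0$. The number $-\tau(i)$ is the threshold of the coordinate $i$. The group $\T^I$ acts on $Y$ coordinatewise, and we define
\[
 G_t=\{g\in\T^I:g_i=1\text{ whenever }t+\tau(i)>0\}\qquad(t\in\rr).
\]
These subgroups decrease as $t$ increases. A \emph{weight} is a finitely supported function $\chi\colon I\to\N$, and we write $g^\chi=\prod_ig_i^{\chi(i)}$. A vector-valued function $\xi$ on $\Omega$ \emph{has weight $\chi$} if
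\[
 \xi(t,r,gy)=g^\chi\xi(t,r,y)\qquad\text{for all }(t,r,y)\in\Omega\text{ and }g\in G_t.
\]
A function may have several weights. Weights add under pointwise products, and the pointwise inner product of two functions of weight $\chi$ has weight $0$.

A map $\Lambda\colon\Omega\to\Omega$ is a \emph{coordinate map of degree $s$} if $\Lambda(t,r,y)=(t+s,r',y')$, where $r'$ is either identically $r$ or constant, and where $y'$ has the following form. There is a partially defined map $\kappa_\Lambda$ from $I$ to $I$ such that
\[
 y'_i=y_{\kappa_\Lambda(i)}\quad\text{and}\quad\tau(\kappa_\Lambda(i))=\tau(i)+s
\]
when $\kappa_\Lambda(i)$ is defined, and $y'_i$ is constant otherwise. A composite of coordinate maps is a coordinate map, the degrees add, and $\kappa_{\Lambda\circ\Lambda'}=\kappa_{\Lambda'}\circ\kappa_\Lambda$. For a weight $\chi$, define a weight $\Lambda^*\chi$ by
\[
 (\Lambda^*\chi)(i')=\sum_{\kappa_\Lambda(i)=i'}\chi(i).
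\]

\begin{lemma}\label{pullback}
If $\xi$ has weight $\chi$ and $\Lambda$ is a coordinate map, then $\xi\circ\Lambda$ has weight $\Lambda^*\chi$.
\end{lemma}
\begin{proof}
Write $\Lambda(t,r,y)=(t+s,r',y')$ and let $g\in G_t$. Put $g'_i=g_{\kappa_\Lambda(i)}$ when $\kappa_\Lambda(i)$ is defined, and $g'_i=1$ otherwise. Then $\Lambda(t,r,gy)=(t+s,r',g'y')$. Since $t+s+\tau(i)=t+\tau(\kappa_\Lambda(i))$, we have $g'\in G_{t+s}$. Finally, $(g')^\chi=g^{\Lambda^*\chi}$.
\end{proof}

We use two families of coordinate maps. For $n\ge1$, and for $m\ge1$ and $1\le j\le k_m$, let
\begin{align*}
 \Lambda_n(t,r,y)&=(t+t_n,r_n,y'),&
 y'_i&=\begin{cases}y^{(n)}_i,&i\in S_n,\\y_{\la_ni},&i\notin S_n,\end{cases}\\
 \Gamma_{m,j}(t,r,y)&=(t,r,y''),&
 y''_i&=\begin{cases}y_i,&i\in I_m,\\y_{\lb_ji},&i\notin I_m.\end{cases}
\end{align*}
They have degrees $t_n$ and $0$. Let $\chi_n$ be the indicator function of $\{\la_ni:i\in S_n\}$.

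Now let $\wh C=C_0(\Omega)$, and let $C\subseteq\wh C$ be the $C^*$-subalgebra of functions of weight $0$. It contains $C_0(\rr\times(0,1])$. Set
\[
 \wh J=\{f\in\wh C\otimes F:q(f(t,1,y^*))=0\text{ for all }t\in\rr\},\qquad J=\wh J\cap(C\otimes F).
\]
These are ideals of $\wh C\otimes F^+$ and $C\otimes F^+$, respectively. The coefficient algebras are
\[
 B=C\oplus J\subseteq\wh B=\wh C\oplus\wh J.
\]

\begin{lemma}\label{coefficients}
The algebras $B$ and $\wh B$ are separable and nuclear, and $\wh B$ is $KK$-equivalent to $D$.
\end{lemma}
\begin{proof}
The first assertion holds because $C$ and $\wh C$ are separable and commutative, $F$ is separable and nuclear, and nuclearity passes to ideals. The factor $(0,1]$ makes $\wh C$ and $\wh C\otimes F$ contractible. The extension
\[
 0\longrightarrow\wh J\longrightarrow\wh C\otimes F\longrightarrow C_0(\rr)\otimes Q\longrightarrow0
\]
is semisplit by nuclearity and has contractible middle term. Its ideal is therefore $KK$-equivalent to the suspension of its quotient \cite[Section~19.5]{Blackadar}, which is $C_0(\rr^4)\otimes D$. Bott periodicity finishes the proof.
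\end{proof}

Let $\pi_0\colon\wh B\to C_0(\Omega)$ be the projection onto the first summand. For $m\ge1$, let $\pi_m\colon\wh B\to C_0(\Omega,M_{k_m})$ be the projection onto $\wh J$ followed by the $m$-th coordinate map of $F$. The family $(\pi_m)_{m\ge0}$ is jointly injective. For $n\ge1$ define
\[
 \wh E_n=C_0(\Omega,\cc^{k_{m_n}}),\qquad(b\xi b')(\omega)=\pi_{m_n}(b)(\Lambda_n\omega)\,\xi(\omega)\,\pi_0(b')(\omega),
\]
with the pointwise inner product, which takes values in $\wh C\subseteq\wh B$. Let $E_n\subseteq\wh E_n$ consist of the functions of weight $\chi_n$. By Lemma~\ref{pullback}, $E_n$ is a correspondence over $B$.

One more summand is needed to reach $\wh J$. For $f\in\wh C$ put
\[
 \psi(f)=f\otimes1+\sum_{m\ge1}\sum_{j=1}^{k_m}(f\circ\Gamma_{m,j}-f)\otimes e^{(m)}_j\in\wh C\otimes F^+.
\]
The series converges in norm. Indeed, $\max_j\|f\circ\Gamma_{m,j}-f\|\to0$ as $m\to\infty$, because the functions depending on finitely many coordinates of $y$ are dense in $\wh C$. The $m$-th block of $\psi(f)$ is $\diag_j(f\circ\Gamma_{m,j})$, so $\psi$ is a $*$-homomorphism. Lemma~\ref{pullback} gives $\psi(C)\subseteq C\otimes F^+$, and $\psi(h)=h\otimes1$ for $h\in C_0(\rr\times(0,1])$. Let $\wh E_0=\wh J$ and $E_0=J$ as right Hilbert modules, with left action $b\xi=\psi(\pi_0(b))\xi$. Finally, set
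\[
 E=\bigoplus_{n\ge0}E_n\subseteq\wh E=\bigoplus_{n\ge0}\wh E_n.
\]
These are separable correspondences over $B$ and $\wh B$.

\begin{lemma}\label{norming}
Let $b\in\wh B_+$, let $0<c<\|b\|$, and let $\omega^0=(t^0,r^0,y^0)\in\Omega$.
\begin{enumerate}
\item There are an open interval $U\ni t^0$, an integer $m\ge0$, a unit vector $v\in\cc^{k_m}$ and infinitely many $n\ge1$ such that $m_n=m$ and
\[
 \langle v,\pi_m(b)(\Lambda_n\omega)v\rangle>c\qquad(\omega\in U\times(0,1]\times Y).
\]
\item For each such $n$ there is $\xi\in E_n$ with $\|\xi\|=1$ and $\langle\xi,b\xi\rangle(\omega^0)>c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\|b\|=\sup_m\|\pi_m(b)\|$, we can choose $m$ and $v$ so that the open set $\{\omega:\langle v,\pi_m(b)(\omega)v\rangle>c\}$ is nonempty. It contains a set
\[
 V\times\{r'\}\times\{y\in Y:y_i=y'_i\text{ for all }i\in S\},
\]
where $V$ is a nonempty open interval, $r'$ is rational, $y'\in Y_0$ and $S$ is finite. Enlarge $S$ so that \eqref{large} holds. Choose $t'\in\qq$ with $t^0+t'\in V$ and let $U=V-t'$. Every $n$ whose tuple is $(m,t',r',S,y')$ satisfies~(1).

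For (2), take $h\in C_0(\rr\times(0,1])$ with $\|h\|=h(t^0,r^0)=1$, and let
\[
 \xi(t,r,y)=h(t,r)\prod_{i\in S_n}\langle y^0_{\la_ni},y_{\la_ni}\rangle\,v.
\]
This function has weight $\chi_n$ and norm one, and $\xi(\omega^0)=v$.
\end{proof}

\begin{lemma}\label{minimal}
If $L$ is a nonzero ideal of $B$ with $\langle E,LE\rangle\subseteq L$, then $L=B$. The module $E$ is full and its left action is injective. The same statements hold for $\wh B$ and $\wh E$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{norming}(2) to a nonzero positive element of $L$. It shows that the ideal $L\cap C$ vanishes at no point of $\Omega$. Every character of $C$ extends to a character of $C_0(\Omega)$, so $C\subseteq L$. For $\xi\in E_0=J$ and $h\in C_0(\rr\times(0,1])$ we now get $(h\otimes1)\xi^*\xi=\langle\xi,h\xi\rangle\in L$. Letting $h$ run through an approximate unit gives $J\subseteq L$, and so $L=B$.

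The closed span of $\langle E,E\rangle$ is an ideal of this kind, so $E$ is full. Injectivity follows from Lemma~\ref{norming}(2). The argument applies to $\wh B$ and $\wh E$ without change.
\end{proof}

For $u\in\rr$ and a function $f$ on $\Omega$, put $(\alpha_uf)(t,r,y)=f(t-u,r,y)$. Coordinate maps commute with translation in $t$. Hence $\alpha$ defines point-norm continuous actions of $\rr$ on $\wh B$ and $\wh E$ which respect both module actions and the inner product.

\begin{lemma}\label{translation}
For $u\ge0$ one has $\alpha_u(B)\subseteq B$ and $\alpha_u(E)\subseteq E$. The increasing unions $\bigcup_{u\ge0}\alpha_{-u}(B)$ and $\bigcup_{u\ge0}\alpha_{-u}(E)$ are dense in $\wh B$ and $\wh E$.
\end{lemma}
\begin{proof}
If $u\ge0$, then $G_t\subseteq G_{t-u}$, so $\alpha_u$ preserves the property of having weight $\chi$. This gives the first assertion.

Let $f$ belong to $\wh C$, to $\wh J$, or to $\wh E_n$ with $n\ge1$. For a finite set $S\subseteq I$, let $y^S$ agree with $y$ on $S$ and with $y^*$ elsewhere. Then $f$ is a norm limit of functions
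\[
 f'(t,r,y)=h(t)f(t,r,y^S),\qquad h\in C_c(\rr),
\]
and these lie in the same space as $f$. In the case of $\wh E_n$ we take $S$ to contain the support of $\chi_n$. Choose $c\in\rr$ with $c+\tau(i)>0$ for all $i\in S$. If $t>c$, every $g\in G_t$ is trivial on $S$. For large $u$, the function $\alpha_uf'$ is supported in $\{t>c\}$, and so it lies in $C$ or $E_n$ in the first and last cases. In the case of $\wh J$ it lies in
\[
 C_0\bigl((c,\infty)\times(0,1]\times(S^3)^S\bigr)\otimes F\subseteq C\otimes F,
\]
and hence in $J$.
\end{proof}

\section{The homotopy equivalence}\label{sec:homotopy}

Put $R=\CT(E)$ and $\wh R=\CT(\wh E)$. In this section we realize $D$ as a corner of $\wh R$, define $A$ as the corresponding corner of $R$, and construct the path $(\Theta_s)$.

\begin{lemma}\label{support}
For every nonzero $x\in R_+$ there is a nonzero $b\in B_+$ with $b\precsim x$ in $R$. The same holds for $\wh B\subseteq\wh R$.
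\end{lemma}
\begin{proof}
The two proofs are identical, and we give the first. Choose a finite sum $\zeta=\sum_k\zeta_k$, with $\zeta_k\in E^{\otimes k}$, such that $\|\langle\zeta,x\zeta\rangle\|=1$. Put $z=\sum_kT_{\zeta_k}$ and $x'=z^*xz$. Then $\Phi(x')=\langle\zeta,x\zeta\rangle$.

There are $n_0\in\N$ and $x''\in R$ such that $\|x'-x''\|<1/4$ and $x''$ is a finite sum of products $T_\mu T_\nu^*$, where each of $\mu,\nu$ is an element of $B$ or an elementary tensor with factors in $E_0\oplus\cdots\oplus E_{n_0}$. Let $n>n_0$ and let $\xi\in E_n$ have norm one. Then $T_\nu^*T_\xi=0$ if $\nu$ has positive length, and $T_\xi^*T_\mu=0$ if $\mu$ has positive length. Hence $T_\xi^*x''T_\xi=\langle\xi,\Phi(x'')\xi\rangle$, and therefore
\[
 \|T_\xi^*x'T_\xi-\langle\xi,\Phi(x')\xi\rangle\|<1/2.
\]
By Lemma~\ref{norming}(2) we can choose $n$ and $\xi$ with $\|\langle\xi,\Phi(x')\xi\rangle\|>1/2$. Then $b=(\langle\xi,\Phi(x')\xi\rangle-1/2)_+$ is nonzero, and $b\precsim T_\xi^*x'T_\xi\precsim x$.
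\end{proof}

\begin{proposition}\label{simple}
The algebras $R$ and $\wh R$ are separable, simple and nuclear. Moreover, $\wh R$ is purely infinite and $KK$-equivalent to $D$.
\end{proposition}
\begin{proof}
Separability is clear. Nuclearity and the $KK$-equivalence follow from Theorem~\ref{pimsner} and Lemmas~\ref{coefficients} and~\ref{minimal}.

By Lemma~\ref{support}, a nonzero ideal of $R$ meets $B$ in a nonzero ideal $L$. Since $\langle\xi,b\eta\rangle=T_\xi^*bT_\eta$, we have $\langle E,LE\rangle\subseteq L$, and Lemma~\ref{minimal} gives $L=B$. The ideal then contains every $T_\xi^*T_\xi$, and hence every $T_\xi$. Thus $R$ is simple, and so is $\wh R$ for the same reason.

Let $0\ne x\in\wh R_+$ and choose $0\ne b\in\wh B_+$ with $b\precsim x$. Take $c$, $U$ and $v$ as in Lemma~\ref{norming}(1), and a nonzero $h\in C_0(U\times(0,1])_+$. For each of the infinitely many $n$ given by that lemma, let $\xi_n=hv\in\wh E_n$. Then
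\[
 T_{\xi_n}^*bT_{\xi_n}\ge ch^2,\qquad T_{\xi_n}^*bT_{\xi_{n'}}=0\quad(n\ne n').
\]
Hence $h^{\oplus l}\precsim b\precsim x$ for every $l$. As $h$ is full, $x$ dominates every positive element of $\wh R$. So $\wh R$ is purely infinite.
\end{proof}

The universal property gives a $*$-homomorphism $R\to\wh R$ extending the inclusions of $B$ and $E$. It is injective since $R$ is simple, and we regard $R$ as a subalgebra of $\wh R$. The universal property also extends $\alpha$ to an action of $\rr$ on $\wh R$, which is point-norm continuous because it is so on the generators. By Lemma~\ref{translation}, the algebras $\alpha_{-u}(R)$ increase with $u$ and have dense union in $\wh R$. In other words,
\begin{equation}\label{halfsided}
 \alpha_u(R)\subseteq R\quad(u\ge0),\qquad\lim_{u\to\infty}\dist(\alpha_u(x),R)=0\quad(x\in\wh R).
\end{equation}

Fix a $KK$-equivalence from $D$ to $\wh R$, and a nonzero projection $p_0\in\wh R$ representing the image of $[1_D]$. By \eqref{halfsided} and functional calculus, for large $u$ there is a projection $p\in R$ with $\|p-\alpha_u(p_0)\|<1$. Then $p$ is homotopic to $p_0$ in $\wh R$. The inclusion of the full corner $p\wh Rp$ in $\wh R$ is a $KK$-equivalence, so $p\wh Rp\cong D$ by Theorem~\ref{classification}(3). We identify these two algebras and define
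\[
 A=pRp\subseteq p\wh Rp=D.
\]
The algebra $A$ is unital, simple and nuclear, and $A\otimes\K\cong R\otimes\K$ by \cite{Brown}.

\begin{lemma}\label{path}
There is a point-norm continuous path $(\theta_u)_{u\ge0}$ of automorphisms of $D$ such that $\theta_0=\id_D$, $\theta_u(A)\subseteq A$ for all $u$, and $\dist(\theta_u(x),A)\to0$ for all $x\in D$.
\end{lemma}
\begin{proof}
The projections $\alpha_u(p)$, $u\ge0$, form a continuous path in $R$. Hence there is a continuous path $(w_u)$ of unitaries in the unitization of $R$ with $w_0=1$ and $w_u\alpha_u(p)w_u^*=p$. Let $\theta_u$ be the restriction of $\Ad w_u\circ\alpha_u$ to $D$. It maps $A$ into $A$. For $x\in D$ and $a\in R$ we have $pw_uaw_u^*p\in A$ and
\[
 \|\theta_u(x)-pw_uaw_u^*p\|\le\|\alpha_u(x)-a\|.
\]
The last assertion now follows from \eqref{halfsided}.
\end{proof}

We next correct this path so that it converges. The second step of the proof is a patching argument of the kind used in \cite{Phillips}.

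\begin{proposition}\label{retraction}
There is a continuous path $(U_u)_{u\ge0}$ of unitaries in $A$, with $U_0=1$, such that $\Ad U_u\circ\theta_u$ converges pointwise to a unital $*$-homomorphism $D\to A$ as $u\to\infty$. Consequently Theorem~\ref{main}\textup{(1)} holds.
\end{proposition}
\begin{proof}
We begin with an observation. Let $(x_u)_{u\ge0}$ be a bounded continuous path in $D$ with $\dist(x_u,A)\to0$. A partition of unity gives a continuous path $(x'_u)$ in $A$ with
\[
 \|x_u-x'_u\|<\dist(x_u,A)+(1+u)^{-1}.
\]
If the $x_u$ are unitaries, then $x'_u$ is invertible for all $u$ in some interval $[u',\infty)$. Take its unitary part there, and extend by a constant on $[0,u']$. This gives a continuous path of unitaries in $A$ whose distance from $x_u$ tends to zero.

\emph{Step 1: a $*$-homomorphism from $D$ to $A$.}
Let $\iota\colon A\to D$ be the inclusion. By the observation, $(\theta_u)$ defines a unital $*$-homomorphism
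\[
 D\longrightarrow C_b([0,\infty),A)/C_0([0,\infty),A),
\]
that is, a unital asymptotic morphism. Its class $\lambda\in KK(D,A)$ sends $[1_D]$ to $[1_A]$. Its composite with $\iota$ is the asymptotic morphism $(\theta_u)_u$, which is homotopic to $\id_D$ through $(\theta_{su})_u$, $0\le s\le1$. Thus $\iota_*(\lambda)=[\id_D]$.

Let $s_1,s_2\in D$ be isometries with orthogonal ranges. For large $u$ there is a row $X\in M_{1,2}(A)$ so close to $(\theta_u(s_1),\theta_u(s_2))$ that $X^*X$ is invertible. The entries of $X(X^*X)^{-1/2}$ are isometries in $A$ with orthogonal ranges, so $1_A$ is properly infinite.

Theorem~\ref{classification}(1) now gives a unital $*$-homomorphism $\beta\colon D\to A$ with class $\lambda$. By Theorem~\ref{classification}(2), applied to $\id_D$ and $\iota\circ\beta$, there is a continuous path $(v_s)_{s\ge0}$ of unitaries in $D$ with
\begin{equation}\label{vs}
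 v_sxv_s^*\longrightarrow\beta(x)\qquad(x\in D).
\end{equation}

\emph{Step 2: making $\theta_u\circ\beta$ converge.}
The maps $\gamma_u=\theta_u\circ\beta$ are unital $*$-homomorphisms from $D$ to $A$. Let $D_0\subseteq D_1\subseteq\cdots$ be finite sets with dense union in $D$. For $n\in\N$, consider the two unital $*$-homomorphisms $D\to C([n,n+1],A)$ that send $x$ to the function $u\mapsto\gamma_u(x)$ and to the constant function $\gamma_n(x)$. They are homotopic. By Theorem~\ref{classification}(2), there is a unitary $f_n\in C([n,n+1],A)$ with
\[
 \|f_n(u)\gamma_u(x)f_n(u)^*-\gamma_n(x)\|<2^{-n-1}\qquad(x\in D_n,\ n\le u\le n+1).
\]
Define a continuous path of unitaries in $A$ recursively by $z_0=1$ and $z_u=z_nf_n(n)^*f_n(u)$ for $n\le u\le n+1$. Using the last estimate at $u$ and at $n$, we obtain
\[
 \|z_u\gamma_u(x)z_u^*-z_n\gamma_n(x)z_n^*\|<2^{-n}\qquad(x\in D_n,\ n\le u\le n+1).
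\]
Hence $\Ad z_u\circ\gamma_u$ converges pointwise to a unital $*$-homomorphism $\gamma\colon D\to A$.

\emph{Step 3: moving the unitaries $v_s$ into $A$.}
Each set $\{v_s:0\le s\le n\}$ is compact. We can therefore choose $0<u_1<u_2<\cdots$, tending to infinity, such that
\[
 \dist(\theta_u(v_s),A)<1/n\qquad(0\le s\le n,\ u\ge u_n).
\]
Let $s(u)$ be zero on $[0,u_1]$ and affine on each $[u_n,u_{n+1}]$, with $s(u_{n+1})=n$. Then $s(u)\to\infty$ and $\dist(\theta_u(v_{s(u)}),A)\to0$. The observation gives a continuous path $(v'_u)$ of unitaries in $A$ with $\|v'_u-\theta_u(v_{s(u)})\|\to0$. For $x\in D$,
\[
 \|v'_u\theta_u(x)v_u'^*-\gamma_u(x)\|\le2\|x\|\,\|v'_u-\theta_u(v_{s(u)})\|+\|v_{s(u)}xv_{s(u)}^*-\beta(x)\|,
\]
which tends to zero by \eqref{vs}. Put $U_u=v_0'^*z_uv'_u$. Then $U_0=1$, and $\Ad U_u\circ\theta_u$ converges pointwise to $\Ad v_0'^*\circ\gamma$.

Finally, set $\Theta_{u/(1+u)}=\Ad U_u\circ\theta_u$ for $u\ge0$, and let $\Theta_1$ be the limit. This path has the three properties in Theorem~\ref{main}(1). The path itself joins $\id_D$ to $\iota\circ\Theta_1$, and its restriction to $A$ joins $\id_A$ to $\Theta_1\circ\iota$.
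\end{proof}

\begin{proposition}\label{allproj}
For every $C^*$-algebra $P$, every nonzero projection in $A\otimes P$ is properly infinite.
\end{proposition}
\begin{proof}
Let $e\in A\otimes P$ be a nonzero projection. The algebra $D\otimes P$ is $\CO_\infty$-stable, so $e\oplus e\precsim e$ in $D\otimes P$ by \cite[Proposition~4.5 and Theorem~4.16]{KR}. Applying $\Theta_1\otimes\id_P$ shows that $e'=(\Theta_1\otimes\id_P)(e)$ satisfies $e'\oplus e'\precsim e'$ in $A\otimes P$. The projections $(\Theta_s\otimes\id_P)(e)$ form a continuous path in $A\otimes P$ from $e$ to $e'$. Hence $e$ is equivalent to $e'$ in $A\otimes P$, and is properly infinite there.
\end{proof}

\section{Projectionless hereditary subalgebras of $A$}\label{sec:hereditary}

In this section we construct the algebras $H_d$ and finish the proofs. We first describe a part of the Fock module of $E$ by scalar functions with known weights.

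A \emph{label} is either a word $\la_n$ with $m_n=0$, or a word $\la_n\lb_j$ with $m_n\ge1$ and $1\le j\le k_{m_n}$. To a label $\ell$ we attach a coordinate map $\Lambda_\ell$ and a weight $\chi_\ell$ by
\[
 \Lambda_{\la_n}=\Lambda_n,\qquad\Lambda_{\la_n\lb_j}=\Gamma_{m_n,j}\circ\Lambda_n,\qquad\chi_{\la_n}=\chi_n,\qquad\chi_{\la_n\lb_j}=\chi_n.
\]
Let $W\subseteq I$ be the set of nonempty products of labels. The factorization into labels is unique, since a new label starts exactly at each letter $\la_n$. For a label $\ell$ and $w\in W$, define recursively
\begin{equation}\label{recursion}
 \Lambda_{\ell w}=\Lambda_w\circ\Lambda_\ell,\qquad\chi_{\ell w}=\Lambda_\ell^*\chi_w+\chi_\ell.
\end{equation}
Then $\Lambda_w$ has degree $\tau(w)$. When $m_n=0$, let $W_n$ be the set of words in $W$ whose rightmost label is $\la_n$. These sets are pairwise disjoint.

\begin{lemma}\label{representatives}
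If $m_n=0$, $w\in W_n$ and $i\in S_n$, then $\chi_w(wi)\ge1$.
\end{lemma}
\begin{proof}
We claim that for every label $\ell$ and every $i'\in I$,
\begin{equation}\label{alternative}
 \chi_\ell(\ell i')=1\qquad\text{or}\qquad\kappa_{\Lambda_\ell}(i')=\ell i'.
\end{equation}
For $\ell=\la_{n'}$, the two alternatives correspond to $i'\in S_{n'}$ and $i'\notin S_{n'}$. Let $\ell=\la_{n'}\lb_j$ and $m=m_{n'}$. If $\lb_ji'\in S_{n'}$, the first alternative holds. Otherwise $i'\notin I_m$ by \eqref{large}. Then $\kappa_{\Gamma_{m,j}}(i')=\lb_ji'$ and $\kappa_{\Lambda_{n'}}(\lb_ji')=\ell i'$, so the second alternative holds.

The lemma is true for $w=\la_n$ by the definition of $\chi_n$. If it is true for $w$, then \eqref{recursion} and \eqref{alternative}, with $i'=wi$, give $\chi_{\ell w}(\ell wi)\ge1$.
\end{proof}

Write $C^-\subseteq C$ and $E_n^-\subseteq E_n$, for $n\ge1$, for the functions that vanish on $\{t\ge0\}$. Let $\CF(E)C$ be the closed span of the products $\zeta f$ with $\zeta\in\CF(E)$ and $f\in C$.

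\begin{lemma}\label{fock}
Suppose that $m_n=0$ and $t_n=0$, and let $\zeta\in E_n^-\otimes_B\CF(E)C$. There are functions $\zeta_w\in C_0(\Omega)$, for $w\in W_n$, such that $\zeta_w$ has weight $\chi_w$, $\zeta_w$ vanishes on $\{t+\tau(w)\ge0\}$, and
\[
 \langle\zeta,\zeta\rangle=\sum_{w\in W_n}|\zeta_w|^2.
\]
\end{lemma}
\begin{proof}
For $w\in W$, let $X_w$ be the space of functions of weight $\chi_w$ in $C_0(\Omega)$. It is a correspondence over $B$, with pointwise inner product, right action through $\pi_0$, and left action of $b$ by multiplication by $\pi_0(b)\circ\Lambda_w$. By Lemma~\ref{pullback} and \eqref{recursion}, the formula
\begin{equation}\label{product}
 X_w\otimes_BX_\ell\longrightarrow X_{\ell w},\qquad\xi\otimes\eta\longmapsto(\xi\circ\Lambda_\ell)\,\eta,
\end{equation}
defines a bimodule map that preserves inner products.

If $m_{n'}=0$, then $E_{n'}=X_{\la_{n'}}$. If $m=m_{n'}\ge1$, we send $b\otimes\eta\in E_0\otimes_BE_{n'}$ to the $k_m$ components of $b\eta\in E_{n'}$, where $b\in J$ acts on the left. This defines a map
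\begin{equation}\label{block}
 E_0\otimes_BE_{n'}\longrightarrow\bigoplus_{j=1}^{k_m}X_{\la_{n'}\lb_j}
\end{equation}
that preserves inner products. It is a bimodule map because the $m$-th block of $\psi(f)$ is $\diag_j(f\circ\Gamma_{m,j})$.

On the right, $E_0$ is supported on the summand $J$ of $B$, and every other $E_{n'}$ is supported on $C$. On the left, the $E_{n'}$ with $n'\ge1$ and $m_{n'}\ge1$ are supported on $J$, and the others, including $E_0$, on $C$. The module $E_n^-\otimes_B\CF(E)C$ is thus the orthogonal direct sum of $E_n^-$ and the products
\[
 E_n^-\otimes_BE_{n_2}\otimes_B\cdots\otimes_BE_{n_k},\qquad k\ge2,\quad n_k\ge1.
\]
In a nonzero product of this kind, the factors after the first fall into consecutive blocks. Each block is either $E_{n'}$ with $m_{n'}=0$, or $E_0\otimes_BE_{n'}$ with $m_{n'}\ge1$.

Applying \eqref{block} and then \eqref{product}, we map each summand into a finite direct sum of modules $X_w$ with $w\in W_n$, preserving inner products. The word $w$ determines $n_2,\dots,n_k$, so different summands use disjoint sets of words. We obtain a map into $\bigoplus_{w\in W_n}X_w$ that preserves inner products, and we let $(\zeta_w)$ be the image of $\zeta$.

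Write $w=w'\la_n$. If $\zeta$ is an elementary tensor with first factor $\xi\in E_n^-$, then $\zeta_w$ is a pointwise multiple of $\xi\circ\Lambda_{w'}$, where $\Lambda_{w'}$ is the identity if $w'$ is empty. This map has degree $\tau(w')=\tau(w)$, since $t_n=0$. Hence $\zeta_w$ vanishes on $\{t+\tau(w)\ge0\}$. The general case follows by linearity and continuity.
\end{proof}

Fix $d\ge1$, and consider the infinite set
\[
 N=\{n\ge1:m_n=0,\ t_n=0,\ S_n=\{\lb_1,\dots,\lb_d\}\}.
\]
Put
\[
 M=\bigoplus_{n\in N}E_n^-\subseteq E,\qquad\CH=\overline{\operatorname{span}}\{T_\xi x:\xi\in M,\ x\in R\},\qquad H=\CH\cap\CH^*.
\]
Here $\CH$ is a closed right ideal of $R$, isomorphic to $M\otimes_BR$ as a Hilbert $R$-module. The algebra $H$ is the corresponding hereditary subalgebra of $R$, and it is isomorphic to the algebra $\K(\CH)$ of compact operators on $\CH$.

\begin{proposition}\label{projectionless}
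The algebra $M_d(H)$ is projectionless.
\end{proposition}
\begin{proof}
Suppose that $e\in M_d(H)$ is a nonzero projection. It is full in $M_d(R)$, and it is properly infinite by Proposition~\ref{allproj}, because $R\otimes\K\cong A\otimes\K$. Choose $h\in C_0(\rr\times(0,1])\subseteq C$ with $0\le h\le1$ and $h(0,1)=1$. Then $h\precsim e$, so there is a column $x\in M_{d,1}(R)$ with $\|x^*ex-h\|<1$. The entries $x_1,\dots,x_d$ of $ex$ belong to $\CH$ and satisfy $\|\sum_lx_l^*x_l-h\|<1$.

Regard $h$ as a vector in $E^{\otimes0}\subseteq\CF(E)$, and let $\zeta_l$ be its image under the operator $x_l$. Then $\zeta_l\in M\otimes_B\CF(E)C$ and
\[
 \Bigl\|\sum_{l=1}^d\langle\zeta_l,\zeta_l\rangle-h^3\Bigr\|<1.
\]
Apply Lemma~\ref{fock} to the components of each $\zeta_l$, and evaluate at $(0,1,y)$. We obtain functions $\zeta_{l,w}$ of weight $\chi_w$, for $1\le l\le d$ and $w\in\bigcup_{n\in N}W_n$, such that
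\[
 \sum_{l,w}|\zeta_{l,w}(0,1,y)|^2>0\qquad(y\in Y).
\]
Moreover $\zeta_{l,w}(0,1,\cdot)=0$ unless $\tau(w)<0$. By compactness of $Y$, there is a finite set $\Sigma$ of pairs $(l,w)$, all with $\tau(w)<0$, such that the functions $\zeta_{l,w}(0,1,\cdot)$ with $(l,w)\in\Sigma$ have no common zero.

The words $w\lb_l$, for $(l,w)\in\Sigma$, are distinct and satisfy $\tau(w\lb_l)<0$. Hence $G_0$ contains the full torus $\T^\Sigma$ acting on these coordinates of $Y$. Fix all other coordinates. Our functions become continuous functions on $(S^3)^\Sigma$ that transform as in Lemma~\ref{euler}, with matrix of exponents
\[
 \bigl(\chi_w(w'\lb_{l'})\bigr)_{(l,w),(l',w')\in\Sigma}.
\]
Its entries are nonnegative, and its diagonal entries are positive by Lemma~\ref{representatives}. Lemma~\ref{euler} gives a common zero, which is a contradiction.
\end{proof}

\begin{proposition}\label{stable}
One has $M_{d+1}(H)\cong A\otimes\K$.
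\end{proposition}
\begin{proof}
Let $n\in N$. For $y\in Y$, write $y_{\la_n\lb_l}=(\sigma_l,\rho_l)\in S^3\subseteq\cc^2$. The polynomial $\prod_{l=1}^d(\sigma_l+\rho_lz)$ is nonzero and has degree at most $d$. Let $(\eta_0(y),\dots,\eta_d(y))$ be its vector of coefficients, divided by its Euclidean norm. The $\eta_j$ are continuous, $\sum_j|\eta_j|^2=1$, and $\eta_j(gy)=g^{\chi_n}\eta_j(y)$ for all $g\in\T^I$. Therefore
\[
 C^-\longrightarrow(E_n^-)^{\oplus(d+1)},\qquad f\longmapsto(\eta_0f,\dots,\eta_df),
\]
is an isometry with adjoint $(\xi_j)\mapsto\sum_j\overline{\eta_j}\xi_j$.

Sum over $n\in N$ and tensor with $R$. This shows that $\CH^{\oplus(d+1)}$ has an orthogonal direct summand isomorphic to $\bigoplus_{n\in N}\overline{C^-R}$. The Hilbert $R$-module $\overline{C^-R}$ is countably generated, and it is full since $C^-\ne0$ and $R$ is simple. A countably infinite direct sum of copies of such a module is isomorphic to $\ell^2(R)$ \cite[Proposition~7.4]{Lance}. By Kasparov's stabilization theorem \cite[Theorem~6.2]{Lance}, $\ell^2(R)$ absorbs the countably generated complement. Thus $\CH^{\oplus(d+1)}\cong\ell^2(R)$, and
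\[
 M_{d+1}(H)\cong\K(\CH^{\oplus(d+1)})\cong R\otimes\K\cong A\otimes\K.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The algebra $A=pRp$ is simple and nuclear by Proposition~\ref{simple}. Parts (1) and (2) are Propositions~\ref{retraction} and~\ref{allproj}.

Since $1_A$ is properly infinite, $A$ contains a sequence $(s_i)$ of isometries with orthogonal ranges. The map $a\otimes e_{ij}\mapsto s_ias_j^*$ identifies $A\otimes\K$ with a hereditary subalgebra of $A$. For each $d$, the algebra $H$ above is hereditary in $R$, and $R$ is hereditary in $R\otimes\K\cong A\otimes\K$. Let $H_d$ be the resulting copy of $H$ in $A$. Propositions~\ref{projectionless} and~\ref{stable} give~(3). In particular $H_1$ is a nonzero projectionless hereditary subalgebra, so $A$ is not purely infinite.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For (1), apply Theorem~\ref{main} to a unital Kirchberg algebra in the UCT class with the given invariant; such an algebra exists by \cite[Section~4.3]{RordamBook}. A unital homotopy equivalence is a $KK$-equivalence, so it preserves the UCT, the $K$-groups and the class of the unit.

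For (2), take $D=\CO_2$. A homotopy equivalence induces an isomorphism of Murray--von Neumann semigroups, and all nonzero projections in $\CO_2\otimes\K$ are equivalent \cite{Cuntz}.

For (3), note that $\CO_2$ has all four properties. The algebra $A$ in (2) has a nonzero projectionless hereditary subalgebra, so it is neither purely infinite nor of real rank zero. Its unit is infinite, so it is not $\mathcal Z$-stable by \cite[Theorem~3]{GJS}. Finite nuclear dimension implies $\mathcal Z$-stability for separable, unital, simple, infinite-dimensional $C^*$-algebras \cite{Winter}, so $A$ has infinite nuclear dimension.
\end{proof}

\end{document}
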